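# Random triangulations have tree distortion $(\log n)^{1/2+o(1)}$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the best embedding of a uniform planar triangulation with $n$ vertices into a random dominating tree has distortion $(\log n)^{1/2+o(1)}$. The same holds for embeddings of its earthmover metric into $L_1$. In both problems the worst case among planar graphs is $\log n$.

The main ingredients are a uniform description of all nearly shortest paths, obtained from the decomposition of the triangulation into layers of independent blocks, and a tree embedding that follows long geodesics and shortens the edges far from them.

## 1 Introduction

A **stochastic tree embedding** of a finite metric space $(X,d)$ is a random weighted tree containing $X$ whose metric satisfies $d_{\rm tree}\ge d$. Its distortion is the maximum of $\mathbb E\,d_{\rm tree}(u,v)/d(u,v)$, and the **tree distortion** $\operatorname{str}(X)$ is the infimum over all such embeddings. This notion goes back to [4, 7] and is a basic tool in approximation and online algorithms. Fakcharoenphol, Rao and Talwar [14] proved that $\operatorname{str}(X)=O(\log |X|)$. The bound is attained by planar graphs, for instance by diamond graphs [17].

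A related quantity is the least distortion $c_1(\mathrm{EMD}(X))$ of an embedding into $L_1$ of the probability measures on $X$ with the **earthmover metric**. It is at most $\operatorname{str}(X)$. For which natural spaces it is $o(\log|X|)$ has been a long-standing question. Improving on Naor and Schechtman [25], Gartland and Ostrovskii [15] recently showed that it has order $\log |X|$ for planar grids and for diamond graphs.

These examples are highly structured, and one may ask whether a typical planar graph behaves like them or like a tree. Miller, Ransford and Yip [24] raised this question for embeddings into Hilbert space, and proved a lower bound of $(\log n)^{1/4-o(1)}$ for random triangulations. For trees and for the earthmover metric, we know of no earlier improvement on the general upper bound, and of no lower bound that is a power of $\log n$. We determine the exponent in both problems.

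**Theorem 1.** *Let $T_n$ be a uniform rooted triangulation of the sphere with $n$ vertices, either simple or with loops and multiple edges allowed. There are constants $c,C>0$ such that, with probability tending to $1$,*
$$c\,\frac{\sqrt{\log n}}{\log\log n}\ \le\ c_1(\mathrm{EMD}(T_n))\ \le\ \operatorname{str}(T_n)\ \le\ C\sqrt{\log n}\,(\log\log n)^{8}.$$

The simple case says that these bounds hold for almost all maximal planar graphs on $n$ labelled vertices.

The lower bound combines two existing ideas. Its detours are a version of the bubbles of [24], and we analyse them through a Sobolev inequality of the kind introduced in [15]. The upper bound is the main difficulty, since it must hold at every edge. Geodesics in random maps are known to coalesce [22, 23], but we need a sharp estimate for all *nearly* shortest paths at once, including those that seek out the atypical parts of the map.

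Our main tool for this is Krikun's decomposition into layers [21], in the form developed by Angel and Ray [6], Curien and Le Gall [12], and Curien and Ménard [13]. As in [6, 12], long-lived trees of blocks serve as barriers to paths. The new observation is that large holes make the set of reachable positions shrink, so that it can be tracked by a nearly critical branching system of intervals.

### 1.1 Outline of proof

The standard construction takes a random partition at each dyadic scale. Every scale costs a constant, and the distortion is $\log n$. This is wasteful even for a path.

A better construction routes each vertex along a fixed family of long geodesics, in the spirit of [1, 2]. A vertex then pays only at the scales where it changes from one geodesic to another. However, most vertices are far from all long geodesics, and they still pay at most scales.

We therefore shorten an edge by a factor $1-\delta$ whenever it pays, and use the shortened metric for the partitions at larger scales. (Similar multiplicative weights are used to study conformal dimension [10, 19].) The total cost per edge is now about $1/\delta$, provided that large distances do not collapse. A path profits from the shortening only by taking a detour whose relative excess length is below $\delta$. Such detours cover a fraction of about $\delta$ of a geodesic, so distances lose a fraction $\delta^2$ per scale. Over $\log n$ scales we can afford $\delta\approx(\log n)^{-1/2}$.

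The same count gives the lower bound. A random path of bounded stretch can afford to branch at about $\sqrt{\log n}$ scales.

**Organization.** Section 2 contains background. Section 3 describes the layers and proves volume estimates. Section 4 studies nearly shortest paths, and Section 5 shows that they follow a fixed family of geodesics. The tree is constructed in Section 6. In Section 7 we prove the lower bound and Theorem 1. Section 8 lists some open questions.

## 2 Background

Throughout, $n$ is large and $c,C$ denote positive constants that may change from line to line. Let $K$ be the power of $4$ in $[\log n,4\log n)$, and let $H=(\log_2K)^2$. A number is **dyadic** if it is an integer power of $2$.

An event holds **with overwhelming probability** (w.o.p.) if it fails with probability $O(n^{-A})$ for every $A$. A failure probability of $e^{-cK^2}$ suffices, even after a union bound over polynomially many events. Until the end of Section 7, $T_n$ may have loops and multiple edges. Paths may repeat vertices, and $|\gamma|$ is the length of $\gamma$.

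### 2.1 Embeddings

For a signed measure $\mu$ on $X$ of total mass zero, let $\|\mu\|$ be the supremum of $\int f\,d\mu$ over $1$-Lipschitz $f$. The earthmover distance between $\mu$ and $\nu$ is $\|\mu-\nu\|$.

**Theorem 2.1.** *Let $X$ be a finite metric space.*

(a) ([11, 18]) $c_1(\mathrm{EMD}(X))\le\operatorname{str}(X)$.

(b) ([25, Lemma 3.1]; see [15] for general $X$) *If $c_1(\mathrm{EMD}(X))<\Delta$, there are finitely many functions $f_i$ on $X$ such that, for all $u,v$ and all $\mu$ of total mass zero,*
$$\sum_i|f_i(u)-f_i(v)|\le d(u,v),\qquad \sum_i\Big|\int f_i\,d\mu\Big|\ge\frac{\|\mu\|}{\Delta}.$$

**Theorem 2.2** ([20, 26]). *For every planar graph with positive edge lengths and every $\Delta>0$, there is a random partition of the vertices into sets of diameter at most $\Delta$ that separates any $u,v$ with probability at most $Cd(u,v)/\Delta$.*

### 2.2 Boltzmann triangulations

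Let $\kappa=12\sqrt3$. The number of rooted triangulations with $n$ vertices has order $\kappa^nn^{-5/2}$. A **Boltzmann triangulation** of the $p$-gon gives probability $\kappa^{-k}/Z(p)$ to each triangulation with $k$ inner vertices. We have $Z(2)=3\sqrt3/4$ and $Z(p)\asymp12^pp^{-5/2}$; see [12, Section 2.1].

**Peeling** reveals the triangle at a chosen boundary edge [5]. After any sequence of peeling steps, the unexplored polygons contain independent Boltzmann triangulations. The following is a consequence of the convergence of these triangulations to the free Brownian disk.

**Theorem 2.3** ([3, Theorem 1.1]). *With probability at least $1/2$, a Boltzmann triangulation of a large $p$-gon has at least $cp^2$ vertices and diameter at most $C\sqrt p$.*

## 3 Layer decomposition

### 3.1 Cones and blocks

The following description is taken from [12, Section 2] and [13, Section 2]. Let $x,y$ be vertices at distance $D\ge2$. For $0\le t\le D-2$, take the faces incident to a vertex at distance less than $D-1-t$ from $y$, and add the components of their complement that do not contain $x$. Call the result $M_t$.

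The boundary of $M_t$ is a simple cycle $\partial_t$ of vertices at distance $D-1-t$ from $y$. We set $\partial_{D-1}=\{y\}$, call $t$ the **depth**, and call $M_0$ the **cone** of $(x,y)$. Write $d_t$ for the graph distance in $M_t$. A path of length at most $k$ that starts on $\partial_{t+k}$ stays in $M_t$.

Each edge $[v,v']$ of $\partial_t$ lies on a triangle of $M_t$ whose third vertex $\varphi(v')$ is on $\partial_{t+1}$. Between this triangle and the preceding one lies a **hole**. It has top vertex $v$ and corners $\varphi(v),\varphi(v')$. Its lower boundary consists of $k\ge0$ edges of $\partial_{t+1}$, the **children** of $[v,v']$, and it is filled by a triangulation of the $(k+2)$-gon. The hole and the triangle form a **block**.

The paths $v,\varphi(v),\varphi^2(v),\dots$ are **canonical geodesics** to $y$. An **interval** $I$ of $\partial_t$ has $|I|$ edges, and may be a single vertex or the whole cycle. Its descendants after $s$ generations form an interval $\varphi^s(I)$. The blocks of $I$ and of all its descendants form the **slice** of $I$, which is bounded by the canonical geodesics from the endpoints of $I$.

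Cones rooted on $\partial_0$ are in bijection with finite forests whose holes have been filled. Let $\mathbb P_q$ be the law of the cone obtained from $q$ independent Galton–Watson trees with independent Boltzmann fillings, where the offspring law is
$$\theta(k)=\kappa^{-1}12^{1-k}Z(k+2)\asymp (k+1)^{-5/2}.$$
This law has mean $1$, and its generating function $\psi$ has iterates
$$\psi^{\circ k}(s)=1-\big(k+(1-s)^{-1/2}\big)^{-2}.\tag{3.1}$$
In particular, generation $k$ of a tree is nonempty with probability $(k+1)^{-2}$.

**Lemma 3.1.** *Let $\mathcal B$ be a set of rooted cones. The probability that some cone of $T_n$, with some root, belongs to $\mathcal B$ is at most $Cn^6\max_{q\le n}\mathbb P_q(\mathcal B)$.*

*Proof.* A cone with $q$ top edges and $N$ vertices has $\mathbb P_q$-probability $12^q\kappa^{1-N}$. The triangulation is recovered from the cone, a triangulation of the $q$-gon, and the position of its root. Give each triangulation weight $\kappa^{-n}$. Those that contain a cone of $\mathcal B$ have total weight at most $Cn^2\sum_{q\le n}12^{-q}Z(q)\mathbb P_q(\mathcal B)$. All triangulations together have weight at least $cn^{-5/2}$. ∎

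Thus statements that are to hold w.o.p. for all cones of $T_n$ may be proved under $\mathbb P_q$, on the event that the cone has at most $n$ vertices. We do this without further comment, taking union bounds over depths, intervals and integer parameters up to $n$.

**Lemma 3.2.** *W.o.p., the following hold in every cone of $T_n$.*

(a) *Every cycle has $|\partial_t|\le K^2D^2$.*

(b) *For $1\le s\le D$, at most $2K^2(D/s)^2$ edges of $\partial_t$ have descendants after $s$ generations.*

(c) *For every interval $I$ and $s\ge1$, the depths at which $I$ has between $1$ and $s^2$ descendants are covered by $K^2$ intervals of length $s$.*

*Proof.* By (3.1), more than $K^2D^2$ trees are all extinct at generation $D$ with probability at most $e^{-cK^2}$. This gives (a), and (b) follows by Chernoff's bound. For (c), a population of at most $s^2$ dies within $s$ generations with probability at least $1/e$. Apply this at successive such depths more than $s$ apart. ∎

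### 3.2 Distances along a cycle

The lower half-plane triangulation is built in the same way from a two-sided sequence of independent trees. Its boundary vertices are indexed by $\mathbb Z$.

**Theorem 3.3** ([12, Section 4]). *For every $\epsilon>0$ there is $C$ such that, for all $\ell\ge1$, with probability at least $1-\epsilon$ every boundary vertex $j$ with $|j|\ge C\ell^2$ is at distance at least $\ell$ from $0$.*

Call an interval **$\ell$-thick** if its endpoints are at distance more than $\ell$ within its slice. A slice can be viewed as a subgraph of the half-plane, so an interval with $C\ell^2$ edges is $\ell$-thick with probability at least $1/2$. Slices of edge-disjoint intervals are independent. Hence an interval with $k$ edges contains an $\ell$-thick one with probability at least $1-2e^{-ck/\ell^2}$.

**Lemma 3.4.** *Condition on the layers above $\partial_t$. The probability that there are $u,v\in\partial_t$ with $d_t(u,v)\le\ell$, such that both arcs between them have at least $k$ edges, is at most $C|\partial_t|k^{-1}e^{-ck/\ell^2}$.*

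*Proof.* Cut the cycle into pieces of about $k/3$ edges, and suppose each piece contains a $3\ell$-thick interval. Then so does each of the two arcs. A path from $u$ to $v$ in $M_t$ must cross one of the two slices from side to side. If the path has length at most $\ell$, the crossing is at most $\ell$ below $\partial_t$. Following the sides up to $\partial_t$ then contradicts thickness. ∎

### 3.3 Volume growth

**Lemma 3.5.** *W.o.p., every ball of $T_n$ of radius $1\le r\le\operatorname{diam}T_n$ has between $K^{-50}r^4$ and $K^2r^4$ vertices. In particular $\operatorname{diam}T_n\ge n^{1/4}/K$.*

*Proof.* For the upper bound we use the recursion of [8], as presented in [16, Section 2]. With weight $g=\kappa^{-1/2}$ per face, it reads
$$R_k=1+gR_k(S_{k-1}+S_k)\quad(k\ge1),\qquad S_k=g(S_k^2+R_k+R_{k+1})\quad(k\ge0),$$
with $R_0=0$. Here $R_1-1$ counts triangulations with a marked vertex $y$ and a marked non-loop edge at $y$.

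The recursion removes one triangle at a time and cuts along geodesics to $y$. A factor $g$ in an equation of index $k$ accounts for a triangle with a vertex at distance $k$ from $y$. So if this factor is replaced by $g_k$, any nonnegative supersolution bounds the corresponding weighted count. The triangles that meet $B(y,r)$ have index at most $r+1$.

Direct substitution shows that a solution is
$$R_k=\sqrt3\Big(1-\frac1{(k+1)^2}\Big),\qquad gS_k=\frac12-\frac1{2\sqrt3}\Big(1+\frac1{(k+1)(k+2)}\Big).$$
The shifted sequence $(R_{k+r},S_{k+r})$ and the constant sequence $(R_\infty,S_\infty)$ also satisfy the two equations. Let $(\rho_k,\varsigma_k)$ be their difference, so that $\rho_k,\varsigma_k\asymp(k+r)^{-2}$.

The equations are quadratic. At the average of the two solutions, the left sides therefore exceed the right sides by $\frac g4\rho_k(\varsigma_{k-1}+\varsigma_k)$ and $\frac g4\varsigma_k^2$. The average thus remains a supersolution if we take $g_k=g(1+cr^{-4})$ for $k\le r+1$ and $g_k=g$ otherwise. At least $|B(y,r)|/3$ triangles meet the ball, so
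$$\mathbb E\sum_y(1+cr^{-4})^{|B(y,r)|/3}\le n^C.$$
Markov's inequality gives the upper bound.

For the lower bound, let $d(x,y)=r\ge K^{10}$ and $s=\lfloor r/K^5\rfloor$. Call a hole *large* if it has between $s^2$ and $2s^2$ lower edges, at least $cs^4$ vertices, and diameter at most $Cs$. Let $p$ be the probability that one tree contains a large hole. By Theorem 2.3,
$$1-p\le\psi(1-p)-cs^{-3}(1-p)^{2s^2}.$$
Since $\psi(1-p)\le1-p+2p^{3/2}$, we get $p\ge cs^{-2}$. Hence, for a large constant $C'$, there is probability at least $c$ that $s^2$ given trees contain a large hole and are all extinct at generation $C's$.

Follow a canonical geodesic from a neighbour of $x$ on $\partial_0$. At each depth divisible by $C's$, test the $s^2$ trees to its right. By Lemma 3.2(c), this is possible at all but $2K^2$ of at least $cK^5$ depths, so w.o.p. one test succeeds. The resulting hole lies in $B(x,2r)$, which therefore has at least $cr^4K^{-20}$ vertices. Every $x$ has a vertex at each distance up to half the diameter, and the bound is trivial for radii below $3K^{10}$. ∎

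## 4 Nearly shortest paths

Let $\gamma$ be a path from $x$ to $y$, with **excess** $E=|\gamma|-D$. Let $\gamma(t)$ be its first vertex on $\partial_t$, and let $t+1+e(t)$ be the time of that visit. The function $e$ is nondecreasing and takes values in $[0,E]$. This section proves that $\gamma$ follows canonical geodesics at most depths.

**Proposition 4.1.** *Fix $A$. W.o.p. the following holds for all $x,y$ and all dyadic $\varepsilon$ and $\sigma_0\le\sigma_1$ such that*
$$K^{-A}\le\varepsilon\le K^{-1/2},\qquad\varepsilon\sigma_0\ge1,\qquad D\le K^A\sigma_0.$$
*Let $\gamma$ be any path from $x$ to $y$, with excess $E$. For all but*
$$H^3(\varepsilon D+E/\varepsilon)+K^3\sigma_1/\varepsilon$$
*depths $t$, we have $t\ge2\sigma_1$, and there is a vertex $b(t)\in\partial_t$ with $d(b(t),\gamma(t))\le3\sigma_0$ such that*
$$\varphi^s(u)=b(t)\quad\text{whenever }\ \sigma_0\le s\le2\sigma_1,\ \ u\in\partial_{t-s},\ \ d(u,\gamma(t-s))\le\varepsilon s/2.$$

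We first work at one dyadic scale $\sigma\ge\sigma_0$. Set $\tau=\varepsilon\sigma$ and $\eta=H\varepsilon$, and note that $\eta\to0$.

### 4.1 Clean cycles and deep holes

Call $\partial_t$ **clean** if any $u,v\in\partial_t$ with $d_t(u,v)\le12\tau$ are joined by an arc of at most $H\tau\,d_t(u,v)$ edges. Apply Lemma 3.4 with $k=\lceil H\tau\ell/2\rceil$ and sum over dyadic $1\le\ell\le16\tau$. This gives
$$\mathbb P(\partial_t\text{ is not clean}\mid\text{layers above }\partial_t)\le C|\partial_t|\tau^{-2}e^{-cH}.\tag{4.1}$$

Consider a hole with lower boundary $u_0,\dots,u_k$. Add to its filling an edge $u_iu_j$ whenever $|i-j|\le H\tau$. In this augmented graph, let $F$ be the distance from the set consisting of the top vertex and the two corners.

The hole is **deep** if $k\ge\sigma^2$ and $F(u_i)>3\tau$ for all $i\in[k/4,3k/4]$. Its **core** is then the interval from $u_{\lceil k/3\rceil}$ to $u_{\lfloor2k/3\rfloor}$. The proof of the next lemma adapts the fences of Caraceni and Curien [9].

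**Lemma 4.2.** *A hole with $k\ge\sigma^2$ lower edges is deep with probability at least $1/2$.*

*Proof.* We construct unexplored polygons $\Pi_i$. Each carries an interval $J_i\subset\{u_1,\dots,u_{k-1}\}$ on its boundary, such that $F>i$ on $J_i$ and on the inner vertices of $\Pi_i$. Start with the whole hole and $J_0=\{u_1,\dots,u_{k-1}\}$.

Let $A_i$ consist of the boundary vertices of $\Pi_i$ outside $J_i$. The *margin* of a vertex of $J_i$ is its distance to $A_i$ along the boundary. Let $O_i$ be the largest margin of a vertex of $J_i$ that is adjacent to $A_i$ in $\Pi_i$.

Peel until all triangles of $\Pi_i$ incident to $A_i$ have been revealed. Let $J_{i+1}$ consist of the vertices with margin greater than $O_i+H\tau$, and stop if there are none. These vertices lie on no revealed triangle, so they belong to a single unexplored polygon $\Pi_{i+1}$. In the augmented graph, every neighbour of $J_{i+1}$ or of an inner vertex of $\Pi_{i+1}$ lies in $J_i$ or inside $\Pi_i$. Hence the required property is preserved.

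In a Boltzmann $p$-gon, the expected number of edges joining two given vertices at boundary distance $j\ge2$ is
$$Z(j+1)Z(p-j+1)/Z(p)\le Cj^{-5/2}.$$
Summing over both endpoints, the conditional probability that $O_i\ge j$ is at most $Cj^{-1/2}$. Thus $\mathbb E\min(O_i,k)\le C\sqrt k$, and
$$\mathbb P\Big(\sum_{i<3\tau}O_i\ge k/8\Big)\le C\tau/\sqrt k\le C\varepsilon.$$
Also $3H\tau^2<k/9$. So with probability at least $1-C\varepsilon$, the interval $J_{3\tau}$ contains the middle half of the lower boundary. ∎

### 4.2 A branching system of intervals

A **band** is a range of depths $[t_0,t_0+4\sigma]$, where $t_0$ is a multiple of $\sigma/2$. Starting from an interval $I\subset\partial_{t_0}$, we evolve a collection of intervals through the band. At each depth $t<t_0+4\sigma$, do the following to each interval separately.

1. If $\tau$ divides $t$, widen the interval by $12H\tau^2$ edges on each side. If this would cover the cycle, take the whole cycle instead.
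2. Replace the interval by its children. Then delete the edges of the core of every deep hole among its blocks, which splits it into subintervals.

Intervals that shrink to a vertex are kept. The intervals at depth $t_0+4\sigma$ are the **offspring** of $I$. We say that $I$ **forks** if a deep hole is met above depth $t_0+7\sigma/2$, or if an edge present at that depth has a descendant at depth $t_0+4\sigma$.

A band is **clean** if $\partial_t$ is clean whenever $t$ is in the band and either $\tau$ divides $t$, or $\partial_t$ contains the lower boundary of a hole with at least $\sigma^2$ lower edges. The path $\gamma$ is **tame** in the band if $t_0+4\sigma+\tau\le D-1$ and
$$e(t_0+4\sigma+\tau)-e(t_0)\le\tau.$$
Finally, an interval $I\subset\partial_t$ **holds** $\gamma$ if $\gamma(t+\tau)\in\varphi^\tau(I)$.

**Lemma 4.3.** *Suppose the band is clean, $\gamma$ is tame in it, and $I\subset\partial_{t_0}$ holds $\gamma$. Then some offspring of $I$ holds $\gamma$. If $I$ does not fork, then all vertices*
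$$u\in\partial_s,\qquad t_0+\tau\le s\le t_0+7\sigma/2,\qquad d(u,\gamma(s))\le\tau,$$
*have canonical geodesics through the same vertex of $\partial_{t_0+4\sigma}$.*

*Proof.* We use induction over the multiples $t$ of $\tau$. Suppose $J\subset\partial_t$ holds $\gamma$, and let $J^+$ be its widening. Take $s\in[t+\tau,t+2\tau]$ and $u\in\partial_s$ with $d(u,\gamma(s))\le\tau$. We claim that
$$u\in\varphi^{s-t}(J^+).\tag{4.2}$$
This is clear if $J^+$ is the whole cycle. Otherwise, follow $\gamma$ from $\gamma(t+\tau)$ to $\gamma(s)$, and continue to $u$ along a geodesic. By tameness, this path has length at most $3\tau$ and stays in $M_t$.

If (4.2) fails, the path meets a side of the slice of $J$ and a side of the slice of $J^+$, both at depth at most $t+4\tau$. An endpoint of $J$ and an endpoint of $J^+$ are then at $d_t$-distance at most $11\tau$. Both arcs between them have at least $12H\tau^2$ edges, contradicting cleanliness.

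Next consider a core deleted at a depth $t'\in(t,t+\tau]$. We show that $\gamma(t+2\tau)$ is not in its slice. The part of $\gamma$ from $\gamma(t'-1)$ to $\gamma(t+2\tau)$ has length at most $3\tau$. Let $v$ be its last vertex on $\partial_{t'}$.

Extend the function $F$ of this hole by zero to the other vertices on or above $\partial_{t'}$. An edge outside $M_{t'}$ changes $F$ by at most $1$. So does an arc of $\partial_{t'}$ with at most $H\tau$ edges. By cleanliness, an excursion of length $\ell\le3\tau$ in $M_{t'}$ therefore changes $F$ by at most $\ell$.

Since $F(\gamma(t'-1))=0$, we get $F(v)\le3\tau$. Thus $v$ is at least $\sigma^2/12$ edges from the core along the cycle. If the rest of the path met the slice of the core, $v$ would be within $d_{t'}$-distance $6\tau$ of an endpoint of the core. Cleanliness excludes this, because $6H\tau^2<\sigma^2/12$.

Together with (4.2) for $u=\gamma(t+2\tau)$, this shows that one of the intervals at depth $t+\tau$ holds $\gamma$, which completes the induction. If $I$ does not fork, there is a single interval at depth $t_0+7\sigma/2$, and it shrinks to a vertex by the end of the band. The last assertion then follows from (4.2). ∎

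**Lemma 4.4.** *There are constants $\alpha,\lambda>0$ such that $V(I)=1+\alpha|I|/\sigma^2$ satisfies*
$$\mathbb E\Big[e^{\lambda\mathbf 1\{I\text{ forks}\}}\sum_{I'\text{ offspring of }I}V(I')\ \Big|\ \text{layers above }\partial_{t_0}\Big]\le(1+C\eta)V(I).$$

*Proof.* Put $\xi=|I|/\sigma^2$. Let $n_j$ be the expected number of intervals after $j$ layers, and $m_j$ their expected total length. An edge has a deep hole with probability at most $C\sigma^{-3}$. By Lemma 4.2, its mean number of undeleted children is at most
$$1-\frac18\sum_{k\ge\sigma^2}k\theta(k)\le1-\frac c\sigma.$$
The widenings add an expected total of at most $96\eta\sigma^2n_{4\sigma}$ edges. Therefore
$$m_j\le\sigma^2\big((1-c/\sigma)^j\xi+96\eta\,n_{4\sigma}\big),\qquad n_{4\sigma}\le1+C(\xi+\eta\,n_{4\sigma}).$$

Let $N\ge1$ be the number of offspring, and $\sigma^2Y$ their total length. Since $\eta\to0$, there are constants $C_0$ and $c_0\in(0,1)$ with
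$$\mathbb EN\le1+C_0(\xi+\eta),\qquad\mathbb EY\le(1-c_0)\xi+C_0\eta,\qquad\mathbb P(I\text{ forks})\le C_0(\xi+\eta).$$
For the last bound, the probability of a fork is at most $\mathbb EN-1+4\sigma^{-2}m_{7\sigma/2}$, by (3.1).

The expectation in the lemma is at most
$$1+(e^\lambda-1)\mathbb P(I\text{ forks})+e^\lambda\,\mathbb E[N-1+\alpha Y].$$
Choose $\lambda<1/2$ with $e^\lambda(1-c_0)\le1-c_0/2$, and take $\alpha=6C_0/c_0$. The last display is then at most $1+\alpha\xi+C\eta$. ∎

*Proof of Proposition 4.1.* We may assume $\sigma_1\le D$. Fix a dyadic $\sigma\in[\sigma_0,\sigma_1]$, and let $m=\lfloor1/\eta\rfloor$. Call a cycle *short* if it has at most $K^{2A+2}\sigma^2$ edges. By Lemma 3.2(a), all cycles in the cones under consideration are short.

Starting from the whole cycle $\partial_{t_0}$, iterate the offspring rule through $m$ consecutive bands. Call $t_0$ *bad* if the cycles in the $m+1$ bands from $t_0$ are short, and either one of the first $m$ bands is not clean or some line of descent forks at least $H$ times.

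By Lemma 4.4, the sum of $e^{\lambda\#\text{forks}}$ over lines of descent has conditional mean at most $CV(\partial_{t_0})\le K^{O(1)}$. On the event that the cycles are short, the expected number of cycles required to be clean is also $K^{O(1)}$. Markov's inequality and (4.1) show that, given the layers above it, $t_0$ is bad with probability at most $K^{O(1)}e^{-cH}$.

Badness is determined by the $m+1$ bands from $t_0$. Split the starting depths into $8(m+1)$ classes, such that these ranges do not overlap within a class. Each class has $K^{O(1)}$ members of depth at most $K^A\sigma$, so it contains $K^2$ bad ones with probability at most $e^{-K^2}$. Thus w.o.p. there are at most $CK^2/\varepsilon$ bad starting depths. This event does not involve $\gamma$.

Now fix $\gamma$. The bands form eight sequences of consecutive bands, and we go down each sequence in turn. Skip a band if $\gamma$ is not tame in it or its starting depth is bad. Otherwise begin a run, starting from the whole cycle, and continue until $m$ bands have passed or $\gamma$ is no longer tame. By Lemma 4.3, some line of descent holds $\gamma$ throughout the run, and it forks fewer than $H$ times.

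Each sequence has at most $2E/\tau+2$ bands in which $\gamma$ is not tame. Hence the number of bands that are skipped, or in which the chosen interval forks, is at most
$$CH(\eta D/\sigma+E/\tau+1)+CK^2/\varepsilon.$$

Associate to each depth $t\ge4\sigma$ the band that ends in $(t-\sigma/2,t]$. Suppose it is neither skipped nor forked. By Lemma 4.3, the vertex $\varphi^s(u)\in\partial_t$ is then the same for all $s\in[\sigma,2\sigma]$ and all $u\in\partial_{t-s}$ within distance $\tau$ of $\gamma(t-s)$. This conclusion fails for at most
$$CH^2(\varepsilon D+E/\varepsilon)+CK^2\sigma/\varepsilon$$
depths.

Sum this bound over the $O(\log K)$ values of $\sigma$. Consecutive scales give the same vertex $b(t)$, since their ranges of $s$ share an endpoint. Finally, discard the at most $E$ depths with $e(t)-e(t-\sigma_0)>\sigma_0$. For the remaining depths, $\gamma(t-\sigma_0)$ is within $\sigma_0$ of $b(t)$ and within $2\sigma_0$ of $\gamma(t)$. ∎

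## 5 Highways

We first show that two geodesics rarely stay at an intermediate distance from each other.

**Lemma 5.1.** *For every integer $A\ge1$ there is an integer $A'$ such that, for every fixed $B$, the following holds w.o.p. If $r\ge K^{A'}$ is dyadic and $P,Q$ are geodesics with $|Q|\le K^Br$, then*
$$\#\{v\in Q:\ r/16<d(v,P)\le5r\}\le K^{-A}|Q|+K^{A'}r.$$

*Proof.* Work in the cone of the endpoints $x,y$ of $Q$. Let $\mathcal S$ be the set of depths $t$ with $d(Q(t),P)\le5r$, and assume it is nonempty. Form a path $\gamma$ that follows $Q$ to depth $\min\mathcal S$, moves to $P$, follows $P$, and rejoins $Q$ at depth $\max\mathcal S$. Its excess is at most $20r$.

Let $t\in\mathcal S$. Since $P$ and $Q$ are geodesics, a point of $P$ near $Q(t)$ is within $Cr$ of the segment of $P$ used by $\gamma$. Comparing distances to $y$ gives $d(Q(t),\gamma(t))\le Cr$. Also $\gamma(t)\in P$, unless $t$ is within $Cr$ of an end of $\mathcal S$.

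Apply Proposition 4.1 to both $Q$ and $\gamma$, with
$$\varepsilon=K^{-A-1},\qquad\sigma_0=r/128,\qquad\sigma_1=Kr/\varepsilon^2.$$
Put $s_0=2Cr/\varepsilon$. Suppose $t$ is exceptional for neither path, and $t-s\in\mathcal S$ for some $s\in[s_0,\sigma_1]$. Taking $u=Q(t-s)$ shows that the two paths have the same $b(t)$. Hence $d(Q(t),\gamma(t))\le6\sigma_0<r/16$.

It remains to count the $t\in\mathcal S$ for which no such $s$ exists. In any window of length $\sigma_1$, these depths are within $s_0$ of one another. The count in the lemma is therefore at most
$$2H^3(\varepsilon D+20r/\varepsilon)+2K^3\sigma_1/\varepsilon+Cr+(D/\sigma_1+1)(s_0+1).$$
The claim follows with $A'=3A+8$. ∎

Let $r_*$ be the least dyadic number greater than $\operatorname{diam}T_n$. For each dyadic $1\le L\le r_*$, choose a maximal set $\mathcal N_L$ of vertices at mutual distances at least $L$. The **highways of rank $L$** are the following geodesics.

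- Each point of $\mathcal N_L$, viewed as a geodesic of length zero.
- If $L\ge K^4$, the canonical geodesics starting from the vertices of $\varphi^{\sigma_1}(\partial_s)$ in the cone of $(x,y)$. Here $\sigma_1=L/K^4$, the depth $s$ is any multiple of $\sigma_1$, and $x,y\in\mathcal N_L$ satisfy $2\le d(x,y)\le2K^2L$.

Every vertex is within distance $L$ of a highway of rank $L$.

By Lemma 3.5, a ball of radius $8K^2L$ contains $K^{O(1)}$ points of $\mathcal N_L$. By Lemma 3.2(b), each pair contributes $K^{O(1)}$ highways. There are $O(K)$ ranks, so for an absolute integer $A_0$, w.o.p.,
$$\text{every ball of radius }4K^2L\text{ meets at most }K^{A_0}\text{ highways of rank at least }L.\tag{5.1}$$

Take $A=2A_0+3$ in Lemma 5.1, and set $\Lambda=K^{2A_0+A'}$. A vertex is **calm at scale $r$** if some highway of rank at least $\Lambda r$ is within distance $r/8$ of it, and no such highway is at a distance in $(r/8,4r]$.

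**Proposition 5.2.** *Let $\beta=CH^3\sqrt K$, with $C$ large. W.o.p. the following holds for every dyadic $r\ge\Lambda$. If the endpoints of a path $\gamma$ are at distance $\ell\ge K^3\Lambda r$, then at most*
$$\beta\big(|\gamma|-\ell+\ell/K\big)$$
*of its vertices, counted with multiplicity, fail to be calm at scale $r$.*

*Proof.* Put $L=\Lambda r$, and suppose first that the endpoints are at distance exactly $\ell_0=K^2L$. Extend $\gamma$ by geodesics to points $x,y\in\mathcal N_L$. The extended path has $D\le2\ell_0$ and $E\le|\gamma|-\ell_0+4L$. All but $E+1$ of its vertices have the form $\gamma(t)$.

Apply Proposition 4.1 with $\varepsilon=K^{-1/2}$, $\sigma_0=r/64$ and $\sigma_1=L/K^4$. Let $t$ be a non-exceptional depth, and choose $s\in[\sigma_1,2\sigma_1]$ such that $\sigma_1$ divides $t-s$. Then $b(t)=\varphi^s(\gamma(t-s))$ lies on a highway $Q$ of rank $L$ belonging to the pair $(x,y)$. Moreover, $d(\gamma(t),b(t))<r/16$.

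So if $\gamma(t)$ is not calm, some highway $P$ of rank at least $L$ satisfies $r/16<d(b(t),P)\le5r$. By (5.1) and Lemma 5.1, the number of such depths is at most
$$K^{2A_0}\big(2K^{2-A}L+K^{A'}r\big)\le2L.$$
Adding the exceptional depths, at most $\beta'(|\gamma|-\ell_0+\ell_0/K)$ vertices are not calm, where $\beta'=CH^3\sqrt K$.

For a general path, cut each time it first reaches distance $\ell_0$ from the previous cut. There are $k$ complete pieces, with $k\ell_0\ge\ell-\ell_0\ge(1-1/K)\ell$. Sum the bound over these pieces, and count every vertex of the remainder. The total is at most
$$\beta'\big(|\gamma|-(1-1/K)k\ell_0\big)+1\le3\beta'\big(|\gamma|-\ell+\ell/K\big).\qquad∎$$

## 6 Embedding into trees

In this section we fix a triangulation for which the conclusion of Proposition 5.2 holds. All randomness comes from the embedding, and all scales are dyadic and at least $1$.

A vertex is **settled at scale $r$** if it is within distance $r/16$ of a vertex that is calm at every scale in $[r,\Lambda r]$. Let $U_r$ be the set of edges with an endpoint that is not settled at scale $r$.

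### 6.1 Shortening the edges

Set $\Gamma=64K^3\Lambda^2$ and $\delta=1/(\beta(1+\log_2\Lambda))$. Define edge lengths by $w_r=1$ for $r<\Gamma^2$, and
$$w_{\Gamma r}(e)=w_r(e)\big(1-\delta\mathbf 1\{e\in U_r\}\big)\qquad(r\ge\Gamma).$$
Sum $\delta w_r(e)\mathbf 1\{e\in U_r\}=w_r(e)-w_{\Gamma r}(e)$ along each progression of ratio $\Gamma$. This gives
$$\sum_rw_r(e)\mathbf 1\{e\in U_r\}\le(1+1/\delta)\log_2\Gamma.\tag{6.1}$$

**Lemma 6.1.** *If $r\le r_*$ and $d(u,v)\ge r/32$, then the $w_r$-distance from $u$ to $v$ is at least $d(u,v)/2$.*

*Proof.* Suppose the statement holds at a scale $r\ge\Gamma$ with a constant $a$ in place of $1/2$. We prove it at scale $\Gamma r$ with the constant $(1-1/K)^2a$. This suffices, since we start with $a=1$ and there are at most $K/4$ steps.

Take a path from $u$ to $v$, where $d(u,v)\ge\Gamma r/32$. Cut it each time it first reaches distance $s=r/32$ from the previous cut, and discard the remainder. Each piece has $w_r$-length at least $as$.

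Replace the pieces by geodesics of length $s$. The endpoints of the resulting path $\gamma'$ are at distance $\ell\ge(1-1/K)d(u,v)\ge K^3\Lambda^2r$.

If a piece contains an edge of $U_r$, all vertices of its replacement are within $r/16$ of an unsettled vertex. Each of them therefore fails to be calm at some scale in $[r,\Lambda r]$. By Proposition 5.2, the number $N$ of such vertices on $\gamma'$ satisfies $\delta N\le|\gamma'|-\ell+\ell/K$. The original path thus has $w_{\Gamma r}$-length at least
$$a(|\gamma'|-\delta N)\ge a(1-1/K)\ell.\qquad∎$$

For each $r<r_*$, apply Theorem 2.2 to the lengths $w_r$ with $\Delta=r/16$. Let $c_r(v)$ be a representative of the part containing $v$. By Lemma 6.1, for every vertex $v$ and every edge $e=uv$,
$$d(v,c_r(v))\le r/4,\qquad\mathbb P\big(c_r(u)\ne c_r(v)\big)\le Cw_r(e)/r.\tag{6.2}$$

### 6.2 The tree

We assign to each vertex $v$ a highway $P_r(v)$ at each scale, working downwards. For all $v$, let $P_{r_*}(v)$ be the single point of $\mathcal N_{r_*}$.

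If $P_{2r}(v)$ is within distance $r$ of $c_r(v)$, set $P_r(v)=P_{2r}(v)$. Otherwise $v$ **switches** at scale $r$. In that case $P_r(v)$ is a highway of highest rank within distance $r$ of $c_r(v)$, with ties broken by a fixed order. A highway chosen at scale $r$ has rank at least $r$, and always $d(v,P_r(v))\le5r/4$.

**Lemma 6.2.** *A vertex that is settled at scale $r$ does not switch at that scale.*

*Proof.* Let $v'$ be within $r/16$ of $v$ and calm at all scales in $[r,\Lambda r]$. Let $r'\ge2r$ be the scale at which $P_{2r}(v)$ was chosen.

If $r'\ge\Lambda r$, this highway has rank at least $\Lambda r$. Otherwise $v'$ is calm at scale $r'$. Then a highway of rank at least $\Lambda r'$ was within $r'$ of $c_{r'}(v)$, so again the chosen one has rank at least $\Lambda r$.

Now $P_{2r}(v)$ is within $3r$ of $v'$. By calmness it is within $r/8$ of $v'$, and hence within $r$ of $c_r(v)$. ∎

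**Proposition 6.3.** *W.o.p., $\operatorname{str}(T_n)\le C\sqrt K(\log K)^8$.*

*Proof.* The *history* of $v$ is the sequence of pairs $(r,c_r(v))$ at its switches. Each initial segment of a history determines a highway. Take a separate copy of that highway for each initial segment that occurs.

If a history is extended by $(r,c)$, join the old and new copies at their vertices nearest to $c$. The joining edge has length equal to the distance between these vertices in $T_n$. Finally, attach each vertex $v$ in the same way to the nearest vertex on the copy of $P_1(v)$.

The result is a tree, and the natural map from its vertices to $T_n$ is $1$-Lipschitz. Hence $d_{\rm tree}\ge d$.

Let $p_r(v)$ be the vertex nearest to $v$ on its copy of $P_r(v)$. At a switch of scale $r$, both attachment points are within $Cr$ of $v$. Since highways are geodesics, $d_{\rm tree}(p_{2r}(v),p_r(v))\le Cr$. Summing over scales gives $d_{\rm tree}(v,p_r(v))\le Cr$.

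Let $e=uv$ be an edge. If the histories of $u$ and $v$ first differ at scale $r$, then $p_{2r}(u)$ and $p_{2r}(v)$ lie on the same copy, so $d_{\rm tree}(u,v)\le Cr$. This can happen only if $c_r(u)\ne c_r(v)$ and one of the two vertices switches. By Lemma 6.2, we then have $e\in U_r$. If the histories never differ, $d_{\rm tree}(u,v)\le C$. By (6.1) and (6.2),
$$\mathbb E\,d_{\rm tree}(u,v)\le C+C\sum_rw_r(e)\mathbf 1\{e\in U_r\}\le C\beta(\log K)^2.$$
The triangle inequality extends the bound to all pairs. ∎

## 7 The lower bound via detours

In this section $\varepsilon=K^{-1/2}$, the scale $\sigma\ge n^{1/5}$ is dyadic, and $\tau=\varepsilon\sigma$. Let $C_1\ge30$ be an integer constant, to be fixed below.

### 7.1 Finding detours

Let $P$ be a canonical geodesic. A **$\sigma$-detour** of $P$ is an edge $[u,v]$ of some cycle $\partial_t$ with the following properties.

- The vertex $a=\varphi^\tau(u)$ lies on $P$.
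- The vertices $z=\varphi^{3\sigma}(u)$ and $z'=\varphi^{3\sigma}(v)$ satisfy $d(z,z')\ge\sigma$.
- The canonical geodesics from $u$ and $v$ first meet at a vertex $a'$ of depth at most $t+C_1\sigma$.

A detour has two **sides** from $a$ to $a'$. One follows $P$ through $z$. The other climbs to $u$, crosses to $v$, and descends through $z'$. It is longer by $2\tau+1$.

**Lemma 7.1.** *W.o.p., whenever $d(x,y)=K^6\sigma$, every canonical geodesic from $\partial_0$ has at least $c\varepsilon K^6$ $\sigma$-detours, lying in distinct ranges of depths $[i(C_1+1)\sigma,(i+1)(C_1+1)\sigma]$.*

*Proof.* Call a tree *fat* if the first $C\sigma^2$ edges of its generation $2\sigma$ exist and form a $20\sigma$-thick interval, and the tree is extinct at generation $C_1\sigma$.

By (3.1), the size of generation $k$, divided by $k^2$ and conditioned to be positive, has limiting Laplace transform $1-\lambda/(1+\sqrt\lambda)^2$. This is not analytic at $0$, so the limit has unbounded support. By Theorem 3.3, the first condition has probability at least $c\sigma^{-2}$. The second fails with probability at most $(C_1\sigma)^{-2}$. We fix $C_1$ so that a tree is fat with probability at least $c\sigma^{-2}$.

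Consider one range, and measure depth from its top. Suppose for now that there is an infinite sequence of independent trees to the right of $P$. At each depth $0\le t<\sigma$, select the first $\tau$ edges to the right of $P$ that do not descend from previously selected edges. The $\sigma\tau$ trees below the selected edges are independent. Order them by depth, and then from left to right.

Let $G_i$ be the event that the $i$th tree, selected at depth $t$, is fat, and that all earlier trees are extinct at depth $t+\tau$. These events are disjoint, since a fat tree survives for $2\sigma$ generations. Moreover,
$$\mathbb P(G_i)\ge c\sigma^{-2}\prod_{j\ge0}\big(1-(j+\tau+1)^{-2}\big)^{\tau}\ge c\sigma^{-2}.$$
So some $G_i$ occurs with probability at least $c\varepsilon$. On $G_i$, the root $[u,v]$ of the fat tree satisfies $\varphi^\tau(u)\in P$.

Return to the cone, and suppose the top cycle of the range has at least $K\sigma^2$ edges. Identify its trees with the first trees of the infinite sequence. Except with probability $Ce^{-cK}$, each half of this cycle contains a $20\sigma$-thick interval.

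The thick interval in the first half survives beyond depth $2\sigma$, so the fat tree descends from the first half. A path from $z$ to $z'$ of length less than $\sigma$ would then have to cross either the thick slice in the fat tree or the thick slice in the second half. It would connect the endpoints of that interval, within its slice, in at most $11\sigma$ steps. Hence $d(z,z')\ge\sigma$.

Thus, given the layers above it, such a range contains a detour with probability at least $c\varepsilon$. This event is determined by the layers in the range. There are at least $cK^6$ ranges, and by Lemma 3.2(c) at most $K^3$ begin with a shorter cycle. Chernoff's bound completes the proof. ∎

We also need the two sides to stay apart. Given $\ell\ge1$, call a depth between $a$ and $a'$ **pinched** if the canonical geodesics from $u$ and $v$ are within distance $\ell$ there. W.o.p., for every detour and every $\ell$,
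$$\text{the pinched depths are covered by }CK^3\text{ intervals of length }\ell.\tag{7.1}$$
Indeed, let $s\ge t+\ell$ be pinched. At depth $s-\ell$ the two geodesics are within $d_{s-\ell}$-distance $3\ell$. By Lemma 3.4, one of the arcs between them has at most $9K^2\ell^2$ edges. That arc is nonempty, and it descends from $[u,v]$ or from the complementary interval. Now apply Lemma 3.2(c).

### 7.2 A random path

**Proposition 7.2.** *W.o.p., $c_1(\mathrm{EMD}(T_n))\ge c\sqrt K/\log K$.*

*Proof.* Let $L_0$ be the largest dyadic number not exceeding the diameter. Put $L_i=K^{-12i}L_0$ and $\sigma_i=K^{-6}L_i$. Let $J$ be the number of $i\ge0$ with $\sigma_i\ge n^{1/5}$. By Lemma 3.5, $J\asymp K/\log K$.

We construct a hierarchy of *segments*. A segment of level $i$ is a pair of vertices at distance $L_i$. Start with one segment of level $0$.

Given a segment $(x,y)$ of level $i<J$, let $P$ be the canonical geodesic from a neighbour of $x$ on $\partial_0$. Choose $\lfloor c\varepsilon K^6\rfloor$ of its $\sigma_i$-detours as in Lemma 7.1. Consider the intervals of depths
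$$[k(1+2/K)L_{i+1},\ k(1+2/K)L_{i+1}+L_{i+1}]\subset[0,L_i-1],\qquad k=0,1,\dots$$
Discard those containing the depth of some $a$, $z$ or $a'$. Also discard those starting at a pinched depth, with $\ell=4L_{i+1}$. By (7.1), at least $(1-4/K)K^{12}$ intervals remain.

Each remaining interval gives a child segment on $P$. If it lies between the ends of a detour, it gives a second child on the other side.

Define a random path for each segment recursively. At level $J$, use a geodesic. At an earlier level, go from $x$ along $P$, choosing the side of each detour by an independent fair coin, and replace each child segment encountered by its own random path. Let $\gamma$ be the path of the initial segment.

Each level increases the length by a factor of at most $1+3\varepsilon^2=1+3/K$. Since $J=o(K)$, we have $|\gamma|\le2L_0$, and $\gamma$ uses segments of total length at least $L_0/2$ at every level.

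The *generation* of a detour $B$ is the number of detours on whose sides it is nested. Let $\mathcal D_j$ be the set of detours of generation $j$. The path $\gamma$ reaches each of them with probability $2^{-j}$. Writing $\sigma_B$ for the scale of $B$, we obtain
$$\sum_j\sum_{B\in\mathcal D_j}2^{-j}\sigma_B\ge c\varepsilon JL_0.\tag{7.2}$$
With independent uniform signs $\xi_B$, define the signed measures
$$\mu_j=2^{-j}\sum_{B\in\mathcal D_j}\xi_B(\delta_{z'_B}-\delta_{z_B}).$$

**The measures have large norm.** We claim that the balls of radius $\sigma_B/4$ around $z'_B$, for $B\in\mathcal D_j$, are disjoint. Define the *region* of a segment $(x,y)$ as
$$\{v:\ d(x,v)+d(v,y)\le(1+1/K)d(x,y)\}.$$
It contains the regions of its children and the balls of its detours.

The regions of different children are disjoint. For different intervals of depths, this follows by comparing distances to $y$. For opposite sides of a detour, it holds because the starting depth is not pinched. Balls of different detours of the segment are disjoint, again by comparing distances to $y$. These balls also avoid the regions of the children on $P$, because $d(z',P)\ge\sigma_i/2$.

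Given two detours of equal generation, consider the last segment from which both descend. Either both belong to that segment, or they descend from different children, or one belongs to it and the other descends from a child on $P$. The claim follows in each case.

Therefore $\sum_{B\in\mathcal D_j}\xi_B(\sigma_B/4-d(\cdot,z'_B))_+$ is $1$-Lipschitz. Integrating it against $\mu_j$ and averaging over the signs gives
$$\mathbb E\|\mu_j\|\ge\frac14\sum_{B\in\mathcal D_j}2^{-j}\sigma_B.\tag{7.3}$$

**A Sobolev inequality.** We show that for every function $f$,
$$\sum_j\mathbb E\Big|\int f\,d\mu_j\Big|\le7\,\mathbb E\sum_{uv\in\gamma}|f(u)-f(v)|.\tag{7.4}$$
By integrating over level sets, it suffices to treat an indicator $f$. Let $p$ be the expectation on the right, and let $N_j$ count the $B\in\mathcal D_j$ with $f(z_B)\ne f(z'_B)$.

For such a $B$, one of these two values differs from $f(a_B)$. Given that $\gamma$ reaches $B$, it therefore changes the value of $f$ between $a_B$ and $a'_B$ with probability at least $1/2$. Detours of one generation occupy disjoint parts of $\gamma$, so $2^{-j}N_j\le2p$. In particular, $N_j=0$ unless $2^{-j}\le2p$. The left side of (7.4) is thus at most
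$$\sum_j2^{-j}\sqrt{N_j}\le\sum_{j:\,2^{-j}\le2p}\sqrt{2p\,2^{-j}}\le7p.$$

Finally, let $\Delta$ and $(f_i)$ be as in Theorem 2.1(b). Summing (7.4) over $i$, and using (7.2) and (7.3), gives
$$c\varepsilon JL_0\le\sum_j\mathbb E\|\mu_j\|\le7\Delta\,\mathbb E|\gamma|\le14\Delta L_0.$$
Hence $\Delta\ge c\varepsilon J\ge c\sqrt K/\log K$. ∎

*Proof of Theorem 1.* When loops and multiple edges are allowed, the theorem follows from Propositions 6.3 and 7.2 and Theorem 2.1(a).

Let $G$ be a uniform rooted simple triangulation with $n$ vertices. Tutte's formula [27] shows that the number of these has order $n^{-5/2}(256/27)^n$. Replace each of the $3n-6$ edges by an independent Boltzmann triangulation of the $2$-gon, and call the result $T$.

The map $T$, rooted on the root face of $G$, determines $G$ and the fillings. Indeed, the faces of $G$ are those not separated from the root face by a cycle of length at most two. Since $Z(2)^3/\kappa=27/256$, each outcome with $N$ vertices has probability at most $Cn^{5/2}\kappa^{-N}$. Consequently, every property that holds w.o.p. for $T_N$ also holds for $T$, with probability tending to $1$.

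A filling has more than $s$ vertices with probability $O(s^{-3/2})$. So with probability tending to $1$, every filling has at most $n^{0.7}$ vertices, and $n\le N\le n^2$. The graph $G$ is isometrically embedded in $T$, which gives the upper bound.

For the lower bound, map the inner vertices of each filling to one of its two boundary vertices. This defines a $1$-Lipschitz retraction $\pi:T\to G$. By Lemma 3.5, it moves each vertex by at most $n^{0.18}$.

Take the functions $f_i$ of Theorem 2.1(b) for $G$, and apply (7.4) in $T$ to $f_i\circ\pi$. Every $\sigma_B$ is at least $n^{1/5}$, so (7.3) holds for $\pi_*\mu_j$ with $1/5$ in place of $1/4$. The last display in the proof of Proposition 7.2 then gives the lower bound for $G$. ∎

## 8 Extensions

**The exact order.** Our two bounds differ by a power of $\log\log n$. The losses come from the factor $H$ in Section 4 and from separating scales by powers of $\log n$. We do not know whether either quantity in Theorem 1 has order exactly $\sqrt{\log n}$.

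**Spanning trees.** The tree of Section 6 may use several copies of the same edge. It would be interesting to achieve the same exponent with a random spanning tree of $T_n$, which is the original setting of [4]. The lower bound applies to that problem as it stands.

**Other maps.** Section 6 uses only planarity and the conclusion of Proposition 5.2. We expect the same exponent for quadrangulations and for other models that converge to the Brownian sphere. Convergence alone does not suffice for our proof, which needs estimates that hold at all scales and locations simultaneously.
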